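\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,mathrsfs,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\dimension}{\mathrm{dim_H}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Positive dimension of the critical almost Mathieu spectrum]
{Positive Hausdorff dimension of the critical almost Mathieu spectrum
by double counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short elementary proof that the spectrum of the critical almost
Mathieu operator has positive Hausdorff dimension whenever the continued
fraction denominators of the frequency grow at most exponentially. The bound
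is explicit and implies the theorems of Helffer--Liu--Qu--Zhou and of Qu--Wang.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The context}
The almost Mathieu operator with coupling $\lambda$, frequency
$\alpha\in(0,1)\setminus\Q$ and phase $\theta\in\T=\R/\Z$ acts on
$\ell^2(\Z)$ by
\[
(H_{\lambda,\alpha,\theta}\phi)_n=\phi_{n+1}+\phi_{n-1}
+2\lambda\cos(2\pi(n\alpha+\theta))\,\phi_n .
\]
Its spectrum $\Sigma_{\lambda,\alpha}$ is the same for all phases. This note
deals with lower bounds for the Hausdorff dimension of that set at the
critical coupling $\lambda=1$, which is Harper's model.

The set $\Sigma_{1,\alpha}$ is always small. Its Lebesgue measure is zero, by
Last \cite{La} and Avila--Krikorian \cite{AK}. Becker--Jitomirskaya--Krasovsky
\cite{BJK} proved that $\dimension(\Sigma_{1,\alpha})\le\frac12$.
Avila--Last--Shamis--Zhou \cite{ALSZ} proved that the dimension is zero if
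$\limsup q_n^{-1}\log q_{n+1}>0$, where the $q_n$ are the denominators of the
convergents of $\alpha=[a_1,a_2,\cdots]$.

The first positive lower bound is due to Helffer--Liu--Qu--Zhou \cite{HLQZ}.
It holds on a dense set of frequencies of positive Hausdorff dimension, and
it rests on the semi-classical renormalization of Helffer--Sj\"ostrand
\cite{HS,HS2}. Recently Qu--Wang \cite{QW} treated almost every frequency
without semi-classical analysis. They pass to a half-line Jacobi matrix, and
deduce the H\"older continuity of its spectral measure from the growth of one
solution of the eigenvalue equation. This deduction is short, and we keep it.
The difficulty lies in the growth estimate, which is the subject of \cite{QW}
from Section~4 onward. There it is obtained by comparing the solution near the
origin with two solutions near the site $q_n$, through matrices relating
different phases, and by bounding a family of truncation operators uniformly.
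Only the scales with $a_{n+1}\ge2048$ are used.

We replace this analysis by one identity. A certain array $W(k,l)$, quadratic
in the solution, turns out to be symmetric. Summing $|W(k,l)|^2$ over a
rectangle, first by rows and then by columns, gives the growth at every scale
and for every irrational frequency.

\subsection{Main results}
The first statement contains \cite[Theorem~1.1]{HLQZ}.

\begin{thm}\label{thm1}
The set
$\mathscr F:=\{\alpha\in(0,1)\setminus\Q:\dimension(\Sigma_{1,\alpha})>0\}$
has full Lebesgue measure and contains all frequencies of bounded type. In
particular, it is dense in $(0,1)\setminus\Q$ and its Hausdorff dimension is
one.
\end{thm}

\begin{rem}
Full measure was first proved in \cite{QW}. Frequencies whose partial
quotients are all small, such as the golden mean, are covered neither by
\cite{HLQZ} nor by \cite{QW}.
\end{rem}

For the quantitative statement, put
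\begin{gather*}
\Lambda(\alpha):=\limsup_{n\to\infty}\frac{\log q_n}{n},\\
A^\ast(\alpha):=\limsup_{n\to\infty}\frac{a_1+\cdots+a_n}{n},\qquad
G_\ast(\alpha):=\liminf_{n\to\infty}(a_1\cdots a_n)^{1/n}.
\end{gather*}

\begin{thm}\label{thm2}
For every $\alpha\in(0,1)\setminus\Q$ with $\Lambda(\alpha)<\infty$,
\begin{equation}\label{main}
\dimension(\Sigma_{1,\alpha})\ge\frac{10^{-4}}{\Lambda(\alpha)} .
\end{equation}
Consequently, whenever $A^\ast(\alpha)<\infty$,
\begin{equation}\label{main2}
\dimension(\Sigma_{1,\alpha})\ge\frac{10^{-4}}{\log(1+A^\ast(\alpha))}
\ge10^{-4}\,\frac{\log G_\ast(\alpha)}{A^\ast(\alpha)} .
\end{equation}
\end{thm}

\begin{rem}
The last bound, which has no content if $A^\ast(\alpha)=\infty$, is that of
\cite[Theorem~1.3]{HLQZ}. Here the constant is absolute and the partial
quotients need not be large. For $\alpha=[n,n,\cdots]$ we get
$10^{-4}/\log(n+1)$ in place of a multiple of $(\log n)/n$. This is the order
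that Wilkinson--Austin \cite{WA} predicted for the box-counting dimension.
\end{rem}

Section~\ref{sec2} states the growth estimate and Section~\ref{sec3} proves
it; this is the new part. Section~\ref{sec4} and the appendix supply, with
full proofs, the steps taken from \cite{QW} and \cite{BJK}.

\section{The growth of the solutions: main statement}\label{sec2}

Fix $\alpha\in(0,1)\setminus\Q$. We write $\N=\{0,1,\dots\}$ and
$\|x\|_\T=\mathrm{dist}(x,\Z)$. We shall use the following standard properties
of continued fractions \cite{Kh}:
\begin{equation}\label{cf}
q_0=1,\qquad q_{n+2}\ge2q_n,\qquad
\|j\alpha\|_\T\ge\frac1{2q_n}\quad(0<|j|<q_n).
\end{equation}
Set
\[
h:=\pi\alpha,\qquad b_n:=2\sin(nh)\quad(n\in\Z).
\]
Then $b_n=0$ if and only if $n=0$, and
\begin{equation}\label{trig}
b_{s+t}+b_{s-t}=2b_s\cos(th).
\end{equation}
Let $J$ be the bounded self-adjoint operator on $\ell^2(\N)$ given by
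\begin{equation}\label{J}
(J\phi)_n=b_{n+1}\phi_{n+1}+b_n\phi_{n-1}.
\end{equation}
No boundary condition is needed, since $b_0=0$. This is Harper's model in the
chiral gauge \cite{WZ,BJK}, and $\sigma(J)\subset\Sigma_{1,\alpha}$ (see
Proposition~\ref{chiral}).

For $z\in\C$, let $u=u(z)$ be the sequence defined by $u_n=0$ for $n<0$,
$u_0=1$, and
\begin{equation}\label{rec}
b_{n+1}u_{n+1}+b_nu_{n-1}=zu_n
\end{equation}
for $n\ge0$. Because $b_0=0$, equation \eqref{rec} holds for all $n\in\Z$.
For a sequence $\phi$ we write $\|\phi\|_N^2:=\sum_{0\le n<N}|\phi_n|^2$.

\begin{thm}\label{growth}
For all $z\in\C$ and $n\in\N$, we have $\|u(z)\|_{q_{10n}}\ge e^{n/400}$.
\end{thm}

\section{Harper's model and self-duality}\label{sec3}

Fix $z\in\C$. For $k\in\N$ and $l\in\Z$, define the finite sums
\[
W(k,l):=\sum_{j\in\Z}(-1)^ju_{k+j}u_{k-j}\cos((2l+1)jh),\qquad
r_k:=\sum_{j\in\Z}|u_{k+j}u_{k-j}|^2 .
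\]

\subsection{The symmetry of $W$}
One may view $W$ as a discrete Wigner function of $u$, with position $k$ and
momentum $l$. We show that these two variables can be exchanged. This is a
form of the Fourier self-duality of the chiral gauge, which underlies
\cite{WZ} and which Jitomirskaya \cite{Ji} used to exclude eigenvalues.
Recurrences in two indices, similar to \eqref{four} below, occur in Riedel's
work on the rotation algebra \cite{Ri}. We do not know an earlier source for
the identity itself.

\begin{prop}\label{sym}
$W(k,l)=W(l,k)$ for all $k,l\in\N$.
\end{prop}

\begin{proof}
We first find a recurrence for $W$ that does not involve $z$.

\medskip
\noindent{\bf Claim:} For $k\ge1$ and $l\ge0$,
\begin{equation}\label{four}
b_{k-l}\big(W(k,l)-W(k-1,l-1)\big)=b_{k+l}\big(W(k-1,l)-W(k,l-1)\big).
\end{equation}

\noindent$\lhd$ The substitution $j\mapsto-1-j$ changes the sign of each term
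of
\[
\sum_{j\in\Z}(-1)^j\cos((2j+1)lh)\,zu_{k+j}\,u_{k-1-j},
\]
so this sum is zero. Expand $zu_{k+j}$ by \eqref{rec}, and replace $j$ by
$j-1$ in the first of the two resulting sums. This gives
\begin{multline*}
\sum_j(-1)^ju_{k+j}u_{k-j}\;b_{k+j}\cos((2j-1)lh)\\
=\sum_j(-1)^ju_{k-1+j}u_{k-1-j}\;b_{k+j}\cos((2j+1)lh).
\end{multline*}
On each side the factor in front of $b_{k+j}$ is even in $j$, so only the even
part of the remaining factor contributes. By \eqref{trig},
\[
2b_{k+j}\cos((2j\mp1)lh)=b_{k\mp l+(2l+1)j}+b_{k\pm l-(2l-1)j},
\]
and by \eqref{trig} again the even part of this function of $j$ is
\[
b_{k\mp l}\cos((2l+1)jh)+b_{k\pm l}\cos((2l-1)jh).
\]
Therefore
\[
b_{k-l}W(k,l)+b_{k+l}W(k,l-1)=b_{k+l}W(k-1,l)+b_{k-l}W(k-1,l-1),
\]
which is \eqref{four}.\hfill$\rhd$

\medskip
By definition, $W(0,l)=1$ and $W(k,-1)=W(k,0)$. So \eqref{four} with $l=0$
gives $W(k,0)=W(k-1,0)$, and hence $W(k,0)=1$ for all $k$. Thus
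\[
D(k,l):=W(k,l)-W(l,k)
\]
vanishes if $k=0$, if $l=0$, or if $k=l$. For $k,l\ge1$, add to \eqref{four}
the same equation with $k$ and $l$ exchanged. Since $b_{l-k}=-b_{k-l}$, we get
\[
b_{k-l}\big(D(k,l)-D(k-1,l-1)\big)=b_{k+l}\big(D(k-1,l)-D(k,l-1)\big).
\]
As $b_{k-l}\ne0$ for $k\ne l$, induction on $k+l$ shows that $D=0$.
\end{proof}

\subsection{The mean square of $W$}
As a function of $l$, $W(k,l)$ is an exponential sum with well separated
frequencies. Its mean square over a long interval is therefore comparable to
$r_k$. This is the classical principle behind Ingham's inequality and the
large sieve \cite{In,Mo}, and a crude version is enough.

\begin{prop}\label{mean}
Let $k,L,c$ be integers with $0\le2k<q_n$ and $L\ge3q_n$. Then
\[
\frac L2\,r_k\le\sum_{|t|<L}\Big(1-\frac{|t|}L\Big)|W(k,c+t)|^2
\le\frac{3L}2\,r_k .
\]
\end{prop}

\begin{proof}
Put $\gamma_j:=(-1)^ju_{k+j}u_{k-j}e^{i(2c+1)jh}$. Then
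$\sum_j|\gamma_j|^2=r_k$, and pairing $j$ with $-j$ shows that
$W(k,c+t)=\sum_{|j|\le k}\gamma_je^{2\pi itj\alpha}$. The sum to be estimated
is thus $\sum_{j,j'}\gamma_j\overline{\gamma_{j'}}\,F((j-j')\alpha)$, where $F$
is the Fej\'er kernel:
\[
F(0)=L,\qquad
0\le F(x)=\frac{\sin^2(\pi Lx)}{L\sin^2(\pi x)}\le\frac1{4L\|x\|_\T^2}.
\]
The terms with $j=j'$ add up to $Lr_k$. By \eqref{cf}, the points $j\alpha$
with $|j|\le k$ are at distance at least $1/(2q_n)$ from each other in $\T$.
Hence, for each $j$,
\[
\sum_{j'\ne j}F((j-j')\alpha)\le2\sum_{s\ge1}\frac{(2q_n)^2}{4Ls^2}
=\frac{\pi^2q_n^2}{3L}\le\frac L2 .
\]
Since $2|\gamma_j\gamma_{j'}|\le|\gamma_j|^2+|\gamma_{j'}|^2$, the terms with
$j\ne j'$ contribute at most $Lr_k/2$ in modulus.
\end{proof}

\subsection{Proof of Theorem \ref{growth}}
Let $Q_n:=\sum_{0\le2k<q_n}r_k$. This is the sum of $|u_s|^2|u_t|^2$ over the
pairs $(s,t)\in\N^2$ for which $s+t$ is even and less than $q_n$. Hence
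\[
Q_0=1,\qquad Q_n\le\|u\|_{q_n}^4 .
\]
Fix $n$, and write $q:=q_n$, $q':=q_{n+10}$ and $L:=\lfloor q'/6\rfloor$. By
\eqref{cf} we have $q'\ge32q$, so $L\ge q'/8\ge4q$. We estimate
\[
X:=\sum_{0\le2k<q}\ \sum_{L<l<3L}|W(k,l)|^2
\]
in two ways.

First fix $k$. Proposition~\ref{mean} with $c=2L$ shows that the sum over $l$
is at least $Lr_k/2$. Thus
\[
X\ge\frac{q'}{16}\,Q_n .
\]

Now fix $l$, and note that $q\le2l<q'$. Apply Proposition~\ref{mean} to
$W(l,\cdot)$, with denominator $q'$, center $0$ and length $3q'$. The weights
$1-k/(3q')$ exceed $9/10$ for $0\le2k<q$. Together with
Proposition~\ref{sym}, this gives
\[
\sum_{0\le2k<q}|W(k,l)|^2=\sum_{0\le2k<q}|W(l,k)|^2\le5q'\,r_l .
\]
Summing over $l$, we find
\[
X\le5q'\,(Q_{n+10}-Q_n).
\]

The two bounds give $Q_{n+10}\ge\frac{81}{80}Q_n\ge e^{1/100}Q_n$ for every
$n$. Therefore $\|u\|_{q_{10n}}^4\ge Q_{10n}\ge e^{n/100}$.\qed

\section{The lower bound for the dimension of the spectrum}\label{sec4}

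It remains to turn Theorem~\ref{growth} into a bound on a measure carried by
the spectrum. The choice of the measure, formula \eqref{v} and its use in
Proposition~\ref{interval} are those of Qu--Wang \cite[Section~3]{QW}.

\subsection{A measure on the spectrum}
Let $\mu$ be the spectral measure of $J$ and $\delta_0$. It is a probability
measure, and it is supported on $\Sigma_{1,\alpha}$ by
Proposition~\ref{chiral}.

\begin{prop}\label{interval}
Let $E\in\R$ and $\epsilon>0$, and let $q$ be one of the denominators $q_n$.
Then
\[
\mu([E-\epsilon,E+\epsilon])\le\frac2{\|u(E+i\epsilon)\|_q}+2\epsilon q^2 .
\]
\end{prop}

\begin{proof}
Let $z:=E+i\epsilon$, $u:=u(z)$ and
\begin{equation}\label{v}
v_n:=\sum_{0\le2j<n}(-1)^j\,\frac{u_{n-1-2j}}{b_{n-j}}\qquad(n\in\N).
\end{equation}

\noindent{\bf Claim:} $(J-z)v=\delta_0$, as an identity between sequences.

\medskip
\noindent$\lhd$ At the site $0$, this follows from $v_0=0$ and $v_1=1/b_1$.
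For $n\ge1$, insert \eqref{v} in $b_{n+1}v_{n+1}+b_nv_{n-1}-zv_n$ and eliminate
$z$ by \eqref{rec}. The result is a combination of the $u_{n-2j}$ with
$0\le2j\le n$. The coefficient of $u_n$ is $1-1=0$. For $j\ge1$, the
coefficient of $(-1)^ju_{n-2j}$ is
\[
\frac{b_{n+1}+b_{n+1-2j}}{b_{n+1-j}}-\frac{b_n+b_{n-2j}}{b_{n-j}},
\]
where we use $b_0=0$ if $2j=n$. Both fractions equal $2\cos(jh)$, by
\eqref{trig}.\hfill$\rhd$

\medskip
For $0<s<q$ we have $|b_s|\ge4\|s\alpha\|_\T\ge1/q$. So on $\{0,\dots,q-1\}$,
$|v|$ is bounded by $q$ times a sum of at most $q$ right shifts of $|u|$. This
gives $\|v\|_q\le q^2\|u\|_q$.

Let $w:=(J-z)^{-1}\delta_0\in\ell^2(\N)$, so that $\|w\|\le1/\epsilon$. By the
claim, $w-v$ solves \eqref{rec} for $n\ge0$, and hence $w-v=w_0u$. It follows
that
\[
|w_0|\,\|u\|_q\le\epsilon^{-1}+q^2\|u\|_q .
\]
On the other hand, the spectral theorem gives
\[
\epsilon|w_0|\ge\epsilon\,\mathrm{Im}\,w_0
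=\int\frac{\epsilon^2\,d\mu(x)}{(x-E)^2+\epsilon^2}
\ge\frac12\,\mu([E-\epsilon,E+\epsilon]).
\]
The last two inequalities prove the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Assume that $\Lambda:=\Lambda(\alpha)$ is finite. By \eqref{cf},
$\Lambda\ge\frac12\log2$. Put
\[
d:=10^{-4}/\Lambda,\qquad\epsilon_n:=e^{-25\Lambda n}.
\]
For large $n$ we have $q_{10n}\le e^{12\Lambda n}$, and so
$\epsilon_nq_{10n}^2\le e^{-\Lambda n}\le e^{-n/400}$. For these $n$ and all
$E\in\R$, Proposition~\ref{interval} and Theorem~\ref{growth} give
\[
\mu([E-\epsilon_n,E+\epsilon_n])\le4e^{-n/400}=4\epsilon_n^d .
\]
An interval $I$ with $\epsilon_{n+1}<|I|\le\epsilon_n$ then satisfies
$\mu(I)\le4e^{1/400}|I|^d\le5|I|^d$. Hence every cover of $\Sigma_{1,\alpha}$ by
sufficiently short intervals $I_j$ has $\sum_j|I_j|^d\ge1/5$. This proves
\eqref{main}.

Assume now that $A:=A^\ast(\alpha)$ is finite. Since
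$q_n\le\prod_{i=1}^n(1+a_i)$, the inequality of arithmetic and geometric means
gives $\Lambda\le\log(1+A)$. It also gives $G_\ast(\alpha)\le A$. As
$\log(1+A)\le\sqrt A$, we conclude that
\[
\frac1\Lambda\ge\frac1{\log(1+A)}\ge\frac{\log(1+A)}A
\ge\frac{\log G_\ast(\alpha)}A ,
\]
and \eqref{main2} follows from \eqref{main}.\qed

\subsection{Proof of Theorem \ref{thm1}}
A frequency of bounded type has $A^\ast(\alpha)<\infty$, so it lies in
$\mathscr F$ by the first inequality in \eqref{main2}. By the Khinchin--L\'evy
theorem \cite[Corollary~3.8]{EW}, $n^{-1}\log q_n\to\pi^2/(12\log2)$ for almost
every $\alpha$. So $\mathscr F$ has full measure by \eqref{main}. A subset of
$(0,1)$ of full measure is dense and has Hausdorff dimension one.\qed

\appendix
\section{The chiral gauge}

The following inclusion is known. It is a consequence of the chiral gauge
transform \cite[Section~3]{BJK}, and also of the simplicity of the irrational
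rotation algebra. We give a direct proof by the usual averaging argument.

\begin{prop}\label{chiral}
$\sigma(J)\subset\Sigma_{1,\alpha}$.
\end{prop}

\begin{proof}
The unitary operators on $\ell^2(\Z)$ given by
\[
(U\phi)_n=-ie^{i(n+1)h}\phi_{n+1},\qquad(V\phi)_n=ie^{-i(n+1)h}\phi_{n+1}
\]
satisfy $VU=e^{2\pi i\alpha}UV$. The operator $\widetilde J:=U+V+U^*+V^*$ acts
by formula \eqref{J}. Since $b_0=0$, it preserves $\ell^2(\N)$ and restricts
there to $J$.

On $\mathcal H:=L^2(\T\times\Z;\ell^2(\Z))$, let
\[
(Sf)(\theta,n)=e^{2\pi i(\theta+n\alpha)}f(\theta,n),\qquad
(Tf)(\theta,n)=f(\theta,n+1).
\]
Then $H:=S+T+S^*+T^*$ is a direct integral of copies of the operators
$H_{1,\alpha,\theta}$, so its spectrum is $\Sigma_{1,\alpha}$. For $m,n\in\Z$,
define $R_{m,n}:\ell^2(\Z)\to\mathcal H$ by
\[
(R_{m,n}\phi)(\theta,n'):=\delta_{nn'}\,e^{-2\pi im(\theta+n\alpha)}\,V^nU^m\phi .
\]
These maps are isometries with mutually orthogonal ranges, and
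\[
S^{\pm1}R_{m,n}=R_{m\mp1,n}U^{\pm1},\qquad
T^{\pm1}R_{m,n}=R_{m,n\mp1}V^{\pm1}.
\]
Hence $R_L:=L^{-1}\sum_{0\le m,n<L}R_{m,n}$ is an isometry. Moreover
$\|HR_L-R_L\widetilde J\|\le4\sqrt{2L}/L$, because each of the four shifts
leaves $2L$ orthogonal boundary terms. For $E\in\R$ and $\phi\in\ell^2(\N)$, it
follows that
\[
\|(J-E)\phi\|=\lim_{L\to\infty}\|(H-E)R_L\phi\|
\ge\mathrm{dist}(E,\Sigma_{1,\alpha})\,\|\phi\| .
\]
Since $J$ is self-adjoint, $E\notin\Sigma_{1,\alpha}$ implies
$E\notin\sigma(J)$.
\end{proof}

\end{document}
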